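\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{On the stability of Navier-Stokes flows around a fast rotating disk in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract}
We prove that the stationary flow $\alpha x^\bot/|x|^2$ outside a rotating disk, with the no-slip boundary condition, is asymptotically stable under small $L^2$ perturbations for every sufficiently large $|\alpha|$. This was previously known only for slow rotation. The admissible size of the perturbations is a fixed power of $|\alpha|$. The result extends to flows with an outflow through the wall, and to nearby flows which are neither symmetric nor stationary.

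\vspace{0.3cm}

\noindent {\bf Keywords}\, Navier-Stokes equations $\cdot$ exterior disk $\cdot$ circular Couette flow $\cdot$ stability at high Reynolds number $\cdot$ scale-criticality

\vspace{0.3cm}

\noindent {\bf Mathematics Subject Classification (2020)}\, 35B35 $\cdot$ 35Q30 $\cdot$ 76D05 $\cdot$ 76E05

\section{Introduction}\label{intro}

Let $\Omega=\{x\in\R^2~|~|x|>1\}$ be filled with a viscous incompressible fluid. Its velocity $u$ and pressure $p$ obey
\begin{equation}\tag{NS}\label{NS}
\left\{\begin{aligned}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p&=f\,,\quad \dv u=0\,, && t>0\,,~x\in\Omega\,,\\
u&=b\,, && t>0\,,~x\in\partial\Omega\,,\\
u&\rightarrow 0\,, && t>0\,,~|x|\rightarrow\infty\,.
\end{aligned}\right.
\end{equation}
We write $x^\bot=(-x_2,x_1)^\top$, $\nabla^\bot=(-\partial_2,\partial_1)^\top$, $\rot u=\partial_1u_2-\partial_2u_1$, and $r=|x|$. When $f=0$ and $b=\alpha x^\bot+mx$ with constants $\alpha$ and $m$, the system has the irrotational stationary solution
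\begin{equation}\label{def.U}
U(x)=\frac{\alpha x^\bot+mx}{|x|^2}\,.
\end{equation}
For $m=0$ this is the circular Couette flow driven by a disk which rotates with angular velocity $\alpha$, and $|\alpha|$ is the Reynolds number. A positive $m$ adds an outflow through the wall. The question studied here is whether $U$ is stable when $|\alpha|$ is large.

More generally, we fix a solution of \eqref{NS} of the form $U+W$, where $W=W(x,t)$ is a solenoidal remainder which decays faster than $U$. If $u$ is another solution with the same $f$ and $b$, then, since $\rot U=0$, the difference $v=u-U-W$ satisfies
\begin{equation}\tag{NS$'$}\label{NSp}
\left\{\begin{aligned}
\partial_t v-\Delta v+U^\bot\rot v+\nabla \pi&=-\dv\,(W\otimes v+v\otimes W+v\otimes v)\,,\quad \dv v=0\,,\\
v|_{\partial\Omega}&=0\,,\qquad v|_{t=0}=v_0\,.
\end{aligned}\right.
\end{equation}
Let $C^\infty_{0,\sigma}(\Omega)$ be the space of smooth solenoidal fields with compact support in $\Omega$. Its closures in $L^2$ and $H^1$ are denoted by $L^2_\sigma(\Omega)$ and $H^1_{0,\sigma}(\Omega)$. The norm of $L^q$ is $\|\cdot\|_q$, and $\|\cdot\|=\|\cdot\|_2$. If $W\in L^\infty(0,\infty;L^4(\Omega)^2)$ and $v_0\in L^2_\sigma(\Omega)$, the classical energy method gives a unique weak solution
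\begin{equation}\label{class}
v\in C([0,\infty);L^2_\sigma(\Omega))\cap L^2_{loc}([0,\infty);H^1_{0,\sigma}(\Omega))
\end{equation}
of \eqref{NSp}, but it gives no bound which is uniform in time. Our result is the following.

\begin{theorem}\label{thm.main}
There are absolute constants $\alpha_0,\gamma>0$ with the following property. For $\kappa\in(\frac12,\frac23]$ and $q\in(1,2]$ there are $\epsilon,C>0$, depending only on $\kappa$ and $q$, such that if
\[
|\alpha|\ge\alpha_0\,,\qquad 0\le m\le|\alpha|^{\frac14}\,,\qquad
\|v_0\|+\sup_{t>0}\big\||x|^\kappa W(t)\big\|_4\le\epsilon|\alpha|^{-\gamma}\,,
\]
then the solution of \eqref{NSp} satisfies
\begin{equation}\label{main.1}
\sup_{t>0}\big(\|v(t)\|+t^{\frac14}\|v(t)\|_4\big)\le C|\alpha|^\gamma\|v_0\|\,,\qquad
\lim_{t\rightarrow\infty}\big(\|v(t)\|+t^{\frac14}\|v(t)\|_4\big)=0\,.
\end{equation}
If moreover $v_0\in L^q(\Omega)^2$, with a norm of any size, then
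\begin{equation}\label{main.2}
\|v(t)\|+t^{\frac14}\|v(t)\|_4\le C|\alpha|^\gamma\,t^{-\frac1q+\frac12}\|v_0\|_q\,,\qquad t>0\,.
\end{equation}
\end{theorem}

\begin{remark}
(i) For $m=0$ and $W=0$ the theorem states that the flow around a fast rotating disk is asymptotically stable in $L^2$. No symmetry, regularity or localization is required of $v_0$. The rate in \eqref{main.2} is that of the heat equation.

\noindent (ii) The condition on $W$ holds if $|W(x,t)|\le\eta|x|^{-1-\delta}$ with $\delta>\kappa-\frac12$ and small $\eta$. The nonsymmetric stationary flows of Hillairet and Wittwer \cite{HW} are constructed in a space of this type. They are therefore stable when their circulation is large and their boundary values are close enough to a pure rotation. The theorem also covers a small periodic modulation of the angular velocity, for which $W$ is an exponentially decaying Stokes layer.

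\noindent (iii) An outflow of any given strength $m$ is stable once the rotation is fast enough.

\noindent (iv) The number $\alpha_0$ comes from a compactness argument and is not explicit, and we have not optimized $\gamma$. We do not treat the bounded range of $\alpha$ between the slow regime of \cite{M} and $\alpha_0$, nor obstacles other than the disk.
\end{remark}

Let us describe what was known. Planar exterior flows which decay like $|x|^{-1}$ are scale-critical. Hishida \cite{H} found that the rotation of an obstacle resolves the Stokes paradox and produces the profile $x^\bot/|x|^2$ at infinity. Higaki, Maekawa, and Nakahara \cite{HMN} then constructed Navier-Stokes flows with this profile around a slowly rotating obstacle of any shape. For large $|\alpha|$, stationary flows close to $\alpha x^\bot/|x|^2$ outside the disk were obtained in \cite{HW} and by Gallagher, Higaki, and Maekawa \cite{GHM}.

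The stability of such flows is not accessible to the energy method, even for small $\alpha$, because the Hardy inequality fails in planar exterior domains. Guillod \cite{G} showed that the method does work for small flows dominated by their flux. For the rotating disk the closest earlier result is due to Maekawa \cite{M}, who proved the local $L^2$ stability of $\alpha x^\bot/|x|^2$ for $|\alpha|\ll1$ by a spectral analysis with Bessel functions. Higaki extended it to small flows in domains close to the exterior disk \cite{Hi1} and to small suction \cite{Hi2}. All of these are results at low Reynolds number.

At high Reynolds number the no-slip condition creates a boundary layer, which may destabilize a flow. For the plane Couette flow in a channel this does not happen, by the theorem of Romanov \cite{R}; see Chen, Li, Wei, and Zhang \cite{CLWZ} for the nonlinear threshold, and Almog and Helffer \cite{AH} for more general profiles. For the circular Couette flow, nonlinear stability was proved by An, He, and Li \cite{AHL} in an annulus and by Li, Zhang, and Zhang \cite{LZZ} in the exterior disk. Both works use a Navier-type condition, under which the vorticity perturbation vanishes on the wall. To our knowledge, Theorem \ref{thm.main} is the first stability result for a large scale-critical stationary flow in a planar exterior domain with the no-slip condition. One has to deal at once with the boundary layer and with the continuous spectrum, which reaches the origin.

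Part of the proof has a parallel in \cite{H,HMN}. There the term $\alpha x^\bot\cdot\nabla$ makes the non-circular part of the whole-plane fundamental solution oscillate, and this removes its logarithmic singularity. The exterior problem is then solved from the whole-plane one by a localized correction, and the nonlinear flow is sought as a circular flow plus a remainder with better decay. For a disk the term $\alpha x^\bot\cdot\nabla$ is absent from the equations, but the differential rotation $\alpha|x|^{-2}x^\bot\cdot\nabla$ of the flow itself can take its place. We show that the oscillation it causes yields, on the non-circular modes and uniformly in $\Re\lambda\geq0$, the Rellich inequality
\[
\big\||x|^{-2}\Phi\big\|+\|\nabla^2\Phi\|\le C|\alpha|^\gamma\,\|(\lambda-\Delta\pm U\cdot\nabla)\Phi\|\,.
\]
For $U=0$ this inequality is false on the modes $e^{\pm i\theta}$, which is one form of the Stokes paradox. For large $|\alpha|$ it also holds with power weights, and this controls the low frequencies. The same oscillation confines the boundary correction to a thin layer. That the correction can restore the no-slip condition is deduced, by a blow-up argument, from Romanov's lemma on the Airy function. The outcome is the estimate \eqref{res.2} below, which gains a power of $|\lambda|$ for localized stresses. This gain is what allows the remainder $W$.

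Two devices are borrowed. The reduction of the no-slip condition to an integral of a Bessel function is from \cite{M}. The splitting into an interior solution and a boundary corrector, and the multiplier in Lemma \ref{lem.osc}, follow the treatment of channel flows in \cite{CLWZ}.

Section \ref{sec.pre} contains the estimates for the ordinary differential operator which describes one angular mode. Section \ref{sec.linear} treats the linearized system, first in the whole plane and then in $\Omega$. Theorem \ref{thm.main} is proved in Section \ref{sec.nonlinear}.

\section{Preliminaries}\label{sec.pre}

Unless stated otherwise, $c$ and $C$ denote positive absolute constants. We set $\C_+=\{\lambda\ne0~|~\Re\lambda\ge0\}$, and we often use that
\begin{equation}\label{elem}
|\lambda X+Y|\ge 2^{-\frac12}(|\lambda|X+Y)\,,\qquad \lambda\in\C_+\,,~~X,Y\ge0\,.
\end{equation}
In this section $n\ge1$ is an integer, $\lambda\in\C_+$, and $\beta,m$ are real numbers with $|m|\le|\beta|^{1/4}$. We consider
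\[
L\phi=-\phi''+m\phi'+(n^2+i\beta+\lambda e^{2s})\phi\,,\qquad s\in\R\,.
\]
Let $z=\lambda^{1/2}$ and $\xi=(n^2+\frac{m^2}4+i\beta)^{1/2}$ be the principal roots, so that $|\arg z|\le\frac\pi4$ and $\Re\xi\ge(|\beta|/2)^{1/2}$. The equation $L\phi=0$ has the independent solutions $e^{ms/2}I_\xi(ze^s)$ and $e^{ms/2}K_\xi(ze^s)$, where $I_\xi$ and $K_\xi$ are the modified Bessel functions. For $g\in C_0^\infty(\R)$ we denote by $L^{-1}g$ the solution of $L\phi=g$ which is a multiple of the first one near $-\infty$ and of the second one near $+\infty$. If $|\beta|$ is large, $L^{-1}g$ and its derivatives are $O(e^{4s})$ as $s\rightarrow-\infty$, and they decay faster than any exponential as $s\rightarrow+\infty$. This justifies the integrations by parts below.

\begin{lemma}\label{lem.osc}
There is $\beta_0$ such that for $|\beta|\ge\beta_0$, $|a|\le2$, $g\in C_0^\infty(\R)$, and $\phi=L^{-1}g$, we have in $L^2(\R)$
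\begin{align}
|\beta|^{\frac23}\|e^{as}\phi\|+|\beta|^{\frac13}\|e^{as}\phi'\|&\le C\|e^{as}g\|\,,\label{osc.1}\\
\|e^{as}\phi''\|+|\lambda|^{\frac12}\|e^{(a+1)s}\phi'\|+|\lambda|\,\|e^{(a+2)s}\phi\|&\le C(n^2+|\beta|)\|e^{as}g\|\,.\label{osc.2}
\end{align}
\end{lemma}

\begin{proof}
By complex conjugation we may assume $\beta>0$. Put $\delta=\beta^{-1/3}\le\frac12$, $u=e^{as}\phi$, and $L_0=L-m\partial_s$. We claim that
\begin{equation}\label{osc.3}
\delta^{-2}\|u\|+\delta^{-1}\|u'\|\le C\|L_0u\|\,.
\end{equation}
The real part of $\langle L_0u,u\rangle$ gives $\|u'\|^2\le\|L_0u\|\|u\|$, so it suffices to bound $\|u\|$. Let $b(s)=\beta+e^{2s}\Im\lambda$. If $\Im\lambda\ge0$, then $b\ge\beta\geq\delta^{-2}$, and the imaginary part of $\langle L_0u,u\rangle$ gives the claim.

Otherwise $b=\beta(1-e^{2(s-s_c)})$ for some $s_c\in\R$, and $|b|\ge\beta\delta=\delta^{-2}$ on the set $E=\{|s-s_c|\ge\delta\}$. Let $\chi$ be the continuous function which equals the sign of $b$ on $E$ and is affine outside $E$. Then $\chi b\ge0$, and the imaginary part of $\langle L_0u,\chi u\rangle$ yields
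\[
\delta^{-2}\int_E|u|^2\dd s\le\|L_0u\|\|u\|+\delta^{-1}\|u'\|\|u\|\,.
\]
Comparing $u(s)$ with $u(s+2\delta)$ for $s\notin E$, we also have $\|u\|^2\le C\int_E|u|^2\dd s+C\delta^2\|u'\|^2$. These inequalities and Young's inequality give $\delta^{-2}\|u\|^2\le C\|L_0u\|\|u\|$, which proves \eqref{osc.3}.

Now $L_0u=e^{as}g-(2a+m)u'+(a^2+am)u$. Since $|m|\delta\le\beta^{-1/12}$, the last two terms are absorbed by the left-hand side of \eqref{osc.3} when $\beta$ is large. This proves \eqref{osc.1}.

Next set $\tilde g=-\phi''+\lambda e^{2s}\phi=g-m\phi'-(n^2+i\beta)\phi$. By \eqref{osc.1} we have $\|e^{as}\tilde g\|\le C(n^2+\beta)\|e^{as}g\|$. Let $Y=|\lambda|\|e^{(a+2)s}\phi\|$ and $Z=|\lambda|^{1/2}\|e^{(a+1)s}\phi'\|$. Multiplying $\tilde g$ by $|\lambda|e^{(2a+2)s}\bar\phi$ and using \eqref{elem}, we find
\[
Y^2+Z^2\le C\big(\|e^{as}\tilde g\|+\|e^{as}\phi'\|\big)Y\,.
\]
This bounds $Y$ and $Z$, and then $\phi''=\lambda e^{2s}\phi-\tilde g$ gives \eqref{osc.2}.
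\end{proof}

We quote the following fact on the Airy function. It is due to Romanov \cite{R}, and it is restated in the section on the Airy function of \cite{CLWZ}.

\begin{lemma}[Romanov]\label{lem.romanov}
The function $A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\Ai(t)\dd t$ has no zeros in the half plane $\Im\zeta\le0$, and $\Re\,(A_0'(\zeta)/A_0(\zeta))<0$ there.
\end{lemma}

The next lemma describes the boundary layer. We set
\[
V(s)=\xi^2+\lambda e^{2s}\,,\qquad d(s)=\max\big\{|V(s)|^{\frac12},\,(|\lambda|e^{2s})^{\frac13}\big\}\,,\qquad D=d(0)\,.
\]
Since $\Re V\ge n^2$ and $|\beta|\le|V|+|\lambda|e^{2s}$, we have
\begin{equation}\label{d.lower}
d(s)\ge n\,,\qquad d(s)\ge(|\beta|/2)^{\frac13}\,.
\end{equation}
The function $K(s)=K_\xi(ze^s)$ solves $K''=VK$, so that $(|K|^2)''=2|K'|^2+2|K|^2\Re V\ge0$. As $K$ tends to zero at $+\infty$, it follows that $|K|$ is decreasing and has no zeros. From now on we normalize $K$ by $K(0)=1$.

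\begin{lemma}\label{lem.layer}
If $\beta_0$ is large enough, then for $|\beta|\ge\beta_0$, $0\le m\le|\beta|^{1/4}$, $n\geq1$, and $\lambda\in\C_+$,
\begin{equation}\label{layer}
\int_0^\infty e^{(4+m)s}|K(s)|\dd s\le\frac CD\,,\qquad
\Big|\int_0^\infty e^{(2-n+\frac m2)s}K(s)\dd s\Big|\ge\frac cD\,.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: decay over one step.} Let $Y\ge1$ be an absolute constant to be chosen; the constants $c$ and $C$ in this step do not depend on it. By \eqref{d.lower} we may take $\beta_0$, depending on $Y$, so large that $(4+m)Y/d(s)\le\frac1{10}$ for all $s$. Fix $s$ and write $d=d(s)$, $s_+=s+Y/d$, and $\Lambda=|\lambda|e^{2s}$. We claim that
\begin{equation}\label{step}
|K(s_+)|\le CY^{-1}|K(s)|\,,\qquad d(s_+)\ge cY^{-\frac13}d\,.
\end{equation}

On $[s,s_+]$ we have $V(s+t)=V(s)+\lambda e^{2s}\tau$, where $\tau=e^{2t}-1$ ranges over $[0,\tau_+]$ and $2Y/d\le\tau_+\le3Y/d$. Thus $V$ is affine in $\tau$. The maximum of $|V|$ is attained at an endpoint, and it is at least $\max\{|V(s)|,\Lambda\tau_+/2\}\ge d^2$. On the quarter of $[0,\tau_+]$ next to that endpoint, $|V|$ is at least half of its maximum. Moreover $\Im V$ changes sign at most once. Hence there is an interval $J\subset[s,s_+]$ of length $|J|\ge cY/d$ on which $|V|\ge d^2/2$ and $\Im V$ has one sign.

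For one choice of the sign we then have $\Re\,(e^{\pm i\pi/4}V)\ge|V|/\sqrt2$ on $J$. Let $\eta$ be a cut-off function supported in $J$, equal to $1$ on its middle half, with $|\eta'|\le C/|J|$. Multiplying $K''=VK$ by $e^{\pm i\pi/4}\eta^2\bar K$ and taking the real part, we get
\[
\int\eta^2|V||K|^2\dd s\le C\int|\eta'|^2|K|^2\dd s\,.
\]
Since $|K|$ is decreasing, this implies $d^2|J||K(s_+)|^2\le C|J|^{-1}|K(s)|^2$, which is the first claim.

The second claim is clear if $\Lambda\ge d^3/(6Y)$. Otherwise $d^2=|V(s)|$, and $|V(s_+)|\ge d^2-\Lambda\tau_+\ge d^2/2$. This proves \eqref{step}. We now fix $Y$ so large that \eqref{step} gives
\[
\frac{|K(s_+)|}{d(s_+)}\le\frac14\,\frac{|K(s)|}{d(s)}\,.
\]

{\it Step 2: the upper bound.} Define $s_0=0$ and $s_{j+1}=(s_j)_+$. Then $s_j\rightarrow\infty$, because $d$ is locally bounded, and $e^{(4+m)s_j}\le2^j$. The integral of $e^{(4+m)s}|K|$ over $[s_j,s_{j+1}]$ is therefore at most $2^{j+1}4^{-j}Y/D$. Hence
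\begin{equation}\label{tail}
D\int_{s_j}^\infty e^{(4+m)s}|K|\dd s\le4Y2^{-j}\,,\qquad Ds_j\le C_j\,,
\end{equation}
where the second bound follows from \eqref{step}, and $C_j$ depends only on $j$. The case $j=0$ is the first estimate in \eqref{layer}.

{\it Step 3: the lower bound.} Suppose that no $c$ and $\beta_0$ work. Then there is a sequence of parameters $(n,\beta,m,\lambda)$ along which $|\beta|\rightarrow\infty$ and
\begin{equation}\label{contra}
\int_0^\infty e^{(2-n+\frac m2)y/D}K(y/D)\dd y\rightarrow0\,.
\end{equation}
By \eqref{d.lower} we have $D\rightarrow\infty$ and $m/D\rightarrow0$. Passing to a subsequence, we may assume that
\[
\frac{V(0)}{D^2}\rightarrow p\,,\qquad\frac{\lambda}{D^3}\rightarrow\ell\,,\qquad\frac{n-2-\frac m2}{D}\rightarrow k\in[0,1]\,.
\]
Here $\Re p\ge0$ and $\max\{|p|,|\ell|\}=1$. Moreover $\Re\ell=0$, since $0\le\Re\lambda\le|V(0)|\le D^2$.

The functions $K(y/D)$ are bounded by $1$ on $[0,\infty)$, and $D^{-2}V(y/D)\rightarrow p+2\ell y$ locally uniformly. A subsequence thus converges in $C^2_{loc}([0,\infty))$ to a bounded solution of
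\[
h''=(p+2\ell y)h\,,\qquad h(0)=1\,.
\]
By \eqref{tail} the tails of the integrals in \eqref{contra} are uniformly small. Hence
\begin{equation}\label{contra2}
\int_0^\infty e^{-ky}h(y)\dd y=0\,.
\end{equation}

If $\ell=0$, then $h=e^{-\sqrt p\,y}$ with $\Re\sqrt p>0$. The integral equals $(k+\sqrt p)^{-1}$, a contradiction.

If $\ell\ne0$, we may assume after complex conjugation that $2\ell=i\nu^3$ with $\nu>0$. Since $h$ is bounded, it is a nonzero multiple of $\Ai(e^{i\pi/6}(\nu y+\zeta_0))$, where $\zeta_0=-ip/\nu^2$ satisfies $\Im\zeta_0\le0$. So $H(y)=\int_y^\infty h$ is a nonzero multiple of $A_0(\nu y+\zeta_0)$. By Lemma \ref{lem.romanov}, $H(0)\ne0$ and $|H|$ is strictly decreasing. Consequently
\[
\int_0^\infty e^{-ky}h\dd y=H(0)-k\int_0^\infty e^{-ky}H(y)\dd y\ne0\,,
\]
which again contradicts \eqref{contra2}.
\end{proof}

\section{Linearized system around a fast rotating flow}\label{sec.linear}

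From now on $0\le m\le|\alpha|^{1/4}$ and $|\alpha|\ge\alpha_0\geq\beta_0$, where $\alpha_0$ is a large absolute constant. In particular $|U|\le2|\alpha|/r$. The letter $M$ stands for any quantity of the form $C|\alpha|^{C}$ with an absolute constant $C$. It may change from line to line.

Let $P$ be the orthogonal projection onto $L^2_\sigma(\Omega)$, which we complexify, and let $A=-P\Delta$ be the Stokes operator. The linearized operator is
\[
A_Uv=Av+P(U^\bot\rot v)\,,\qquad D(A_U)=D(A)=H^1_{0,\sigma}(\Omega)\cap H^2(\Omega)^2\,.
\]
It is closed, since $\|\rot v\|=\|\nabla v\|=\|A^{1/2}v\|$. The aim of this section is the next theorem.

\begin{theorem}\label{thm.res}
For every $\lambda\in\C_+$ the operator $\lambda+A_U$ has a bounded inverse $R(\lambda)$. For $f\in L^2_\sigma(\Omega)$, $F\in C_0^\infty(\Omega)^{2\times2}$, and $0\le\kappa\le\frac23$,
\begin{align}
|\lambda|\,\|R(\lambda)f\|+|\lambda|^{\frac12}\|\nabla R(\lambda)f\|&\le M\|f\|\,,\label{res.1}\\
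\|R(\lambda)P\dv F\|&\le M|\lambda|^{-\frac{1-\kappa}2}\|r^\kappa F\|\,.\label{res.2}
\end{align}
\end{theorem}

We say that a scalar, vector, or tensor field is {\it of mode $n$} if its components in the polar frame $(e_r,e_\theta)$ have the form $g(r)e^{in\theta}$. Different modes are orthogonal in $L^2$ with any radial weight. They are preserved by $\nabla$, $\dv$, $\rot$, $P$, and $A_U$. It is therefore enough to prove Theorem \ref{thm.res} on each mode, with bounds independent of $n$. By complex conjugation we may assume $n\ge0$. The energy method will apply except in the range
\begin{equation}\label{range}
1\le n\le C_0|\alpha|\,,\qquad\lambda\in\C_+\,,\quad|\lambda|\le16\alpha^2\,,
\end{equation}
where $C_0\ge9$ is an absolute constant fixed in Section \ref{subsec.ext}.

\subsection{Estimates in the whole plane}\label{subsec.whole}

In this subsection \eqref{range} is assumed, and the norms are taken over $\R^2$. Since $\rot(U^\bot\omega)=U\cdot\nabla\omega$, the vorticity is governed by
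\[
\cL=\lambda-\Delta+U\cdot\nabla\,.
\]
On mode $n$, and in the variable $s=\log r$, the operator $r^2\cL$ is the operator $L$ of Section \ref{sec.pre} with $\beta=\alpha n$. The formal adjoint $\cL^*=\bar\lambda-\Delta-U\cdot\nabla$ corresponds to the parameters $(\bar\lambda,-\beta,-m)$. This defines $\cL^{-1}h$ and $(\cL^*)^{-1}h$ for $h\in C_0^\infty(\R^2\setminus\{0\})$ of mode $n$.

\begin{lemma}\label{lem.rellich}
Let $|\sigma|\le1$. For such $h$, both $\Phi=\cL^{-1}h$ and $\Phi=(\cL^*)^{-1}h$ satisfy
\[
\|r^{\sigma-2}\Phi\|+\|r^{\sigma-1}\nabla\Phi\|+\|r^\sigma\nabla^2\Phi\|+|\lambda|^{\frac12}\|r^\sigma\nabla\Phi\|\le M\|r^\sigma h\|\,.
\]
\end{lemma}

\begin{proof}
Write $\Phi=\phi(s)e^{in\theta}$ and $r^2h=g(s)e^{in\theta}$, and let $a=\sigma-1$. Then $\|r^\sigma h\|^2=2\pi\|e^{as}g\|^2_{L^2(\R)}$, and
\[
r|\nabla\Phi|\le|\phi'|+n|\phi|\,,\qquad r^2|\nabla^2\Phi|\le C(|\phi''|+n|\phi'|+n^2|\phi|)\,.
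\]
The claim follows from Lemma \ref{lem.osc}, since $n^2+|\beta|\le M$ and
$|\lambda|\|e^{(a+1)s}\phi\|^2\le|\lambda|\|e^{(a+2)s}\phi\|\|e^{as}\phi\|$.
\end{proof}

Let $\omega=\omega(r)e^{in\theta}$ be bounded and rapidly decreasing. The Biot-Savart law reads
\begin{equation}\label{BS}
\cB[\omega]=\nabla^\bot\big(\psi(r)e^{in\theta}\big)\,,\qquad
\psi(r)=-\frac1{2n}\int_0^\infty\Big(\frac{\min\{r,t\}}{\max\{r,t\}}\Big)^n\omega(t)\,t\dd t\,.
\end{equation}
We have $\rot\cB[\omega]=\omega$ and $\|\nabla\cB[\omega]\|=\|\omega\|$. Integrating by parts and using $n|\psi|/r\le|\cB[\omega]|$, we also obtain
\begin{equation}\label{BS.est}
\|\cB[\omega]\|\le\|r\omega\|\,.
\end{equation}

\begin{lemma}\label{lem.whole}
Let $f\in C_0^\infty(\Omega)^2$ be of mode $n$, and set $\omega^1=\cL^{-1}\rot f$ and $v^1=\cB[\omega^1]$.

\noindent{\rm (i)} We have $|\lambda|\|v^1\|+|\lambda|^{\frac12}\|\omega^1\|+\|r^{-1}\omega^1\|\le M\|f\|$.

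\noindent{\rm (ii)} If $f=\dv F$ with $F\in C_0^\infty(\Omega)^{2\times2}$ of mode $n$, then for $0\le\kappa\le1$,
\[
\|\omega^1\|\le M\|F\|\,,\qquad\|v^1\|\le M|\lambda|^{-\frac{1-\kappa}2}\|r^\kappa F\|\,.
\]
\end{lemma}

\begin{proof}
For $h$ as in Lemma \ref{lem.rellich} and $\Phi=(\cL^*)^{-1}h$ we have
\begin{equation}\label{dual}
\langle\omega^1,h\rangle=-\langle f,\nabla^\bot\Phi\rangle\,.
\end{equation}
Testing $\cL\omega^1=\rot f$ with the stream function of $v^1$ gives
\[
\lambda\|v^1\|^2+\|\omega^1\|^2=\langle f,v^1\rangle-\langle U^\bot\omega^1,v^1\rangle\,,
\]
and hence
\begin{equation}\label{energy.whole}
|\lambda|\|v^1\|^2\le|\langle f,v^1\rangle|+2|\alpha|\,\|r^{-1}\omega^1\|\|v^1\|\,.
\end{equation}

(i) Lemma \ref{lem.rellich} with $\sigma=0$ and $\sigma=1$ gives $\|\nabla\Phi\|\le M|\lambda|^{-1/2}\|h\|$ and $\|\nabla\Phi\|\le M\|rh\|$. By \eqref{dual} this proves the two bounds on $\omega^1$. The bound on $v^1$ then follows from \eqref{energy.whole}.

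(ii) One more integration by parts in \eqref{dual} gives $|\langle\omega^1,h\rangle|\le\|r^\sigma F\|\|r^{-\sigma}\nabla^2\Phi\|$. Thus Lemma \ref{lem.rellich} implies
\begin{equation}\label{omega.F}
\|r^\sigma\omega^1\|\le M\|r^\sigma F\|\,,\qquad|\sigma|\le1\,.
\end{equation}
The case $\sigma=0$ is the first claim. For the second one let $\rho_0=|\lambda|^{-1/2}$. By linearity and a radial partition of unity, we may assume that $F$ is supported either in $\{r\le2\rho_0\}$ or in $\{r\ge\rho_0\}$.

In the first case \eqref{BS.est} and \eqref{omega.F} give $\|v^1\|\le M\|rF\|\le M\rho_0^{1-\kappa}\|r^\kappa F\|$. In the second case \eqref{omega.F} gives
\[
\|r^{-1}\omega^1\|\le M\rho_0^{-1}\|F\|\,,\qquad|\langle f,v^1\rangle|\le\|F\|\|\omega^1\|\le M\|F\|^2\,.
\]
Then \eqref{energy.whole} yields $\|v^1\|\le M\rho_0\|F\|\le M\rho_0^{1-\kappa}\|r^\kappa F\|$.
\end{proof}

\subsection{Estimates in the exterior disk}\label{subsec.ext}

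\begin{proof}[Proof of Theorem \ref{thm.res}]
The equation $(\lambda+A_U)v=f$ is equivalent to $\mathfrak b(v,\varphi)=\langle f,\varphi\rangle$ for all $\varphi\in H^1_{0,\sigma}(\Omega)$, where
\[
\mathfrak b(v,\varphi)=\lambda\langle v,\varphi\rangle+\langle\nabla v,\nabla\varphi\rangle+\langle U^\bot\rot v,\varphi\rangle\,.
\]
Suppose that on a given mode
\begin{equation}\label{coercive}
|\lambda|\|v\|^2+\|\nabla v\|^2\le M|\mathfrak b(v,v)|\,.
\end{equation}
Then the Lax-Milgram theorem gives the existence of $R(\lambda)$ on this mode, and \eqref{res.1}. It also shows that $w=R(\lambda)^*h$, which solves $\mathfrak b(\varphi,w)=\langle\varphi,h\rangle$, satisfies
\begin{equation}\label{adj.1}
|\lambda|\|w\|+|\lambda|^{\frac12}\|\nabla w\|\le M\|h\|\,.
\end{equation}
By duality, \eqref{res.2} then follows from
\begin{equation}\label{adj.2}
\|r^{-\kappa}\nabla w\|\le M|\lambda|^{-\frac{1-\kappa}2}\|h\|\,.
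\end{equation}
We use this scheme in the first three of the following four cases.

\medskip
\noindent{\it Case 1: $|\lambda|\ge16\alpha^2$.} Here $|\langle U^\bot\rot v,v\rangle|\le2|\alpha|\|\nabla v\|\|v\|\le\frac14(|\lambda|\|v\|^2+\|\nabla v\|^2)$, so \eqref{coercive} follows from \eqref{elem}. Since $r\ge1$ and $|\lambda|\ge1$, the estimate \eqref{adj.2} is a consequence of \eqref{adj.1}.

\medskip
\noindent{\it Case 2: $n=0$.} Now $v=g(s)e_\theta$ and $\varphi=\tilde g(s)e_\theta$ with $s=\log r$, and
\[
\mathfrak b(v,\varphi)=\lambda\langle v,\varphi\rangle+2\pi\int_0^\infty\big(g'\overline{\tilde g'}+g\overline{\tilde g}+m(g'+g)\overline{\tilde g}\big)\dd s\,,\qquad
|\nabla v|^2=\frac{|g'|^2+|g|^2}{r^2}\,.
\]
As $m\ge0$, we have $\Re\mathfrak b(v,v)\ge\Re\lambda\,\|v\|^2+\|\nabla v\|^2$ and $|\Im\lambda|\|v\|^2\le|\mathfrak b(v,v)|+m\|\nabla v\|^2$. This gives \eqref{coercive}.

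Write $w=g(s)e_\theta$ and take $\varphi=r^{-2\kappa}w$. Integration by parts shows that
\begin{align*}
\Re\mathfrak b(\varphi,w)&\ge2\pi\int_0^\infty e^{-2\kappa s}\Big(|g'|^2+\big(1-2\kappa^2+m(1-\kappa)\big)|g|^2\Big)\dd s
\ge\frac19\|r^{-\kappa}\nabla w\|^2\,.
\end{align*}
With $\vartheta=\frac{2\kappa}{1+\kappa}$, H\"older's inequality and $|w|/r\le|\nabla w|$ then give
\[
\|r^{-\kappa}\nabla w\|^2\le9\|h\|\|r^{-2\kappa}w\|\le9\|h\|\,\|r^{-\kappa}\nabla w\|^\vartheta\|w\|^{1-\vartheta}\,.
\]
Hence $\|r^{-\kappa}\nabla w\|\le C\|h\|^{\frac{1+\kappa}2}\|w\|^{\frac{1-\kappa}2}$, and \eqref{adj.1} implies \eqref{adj.2}.

\medskip
\noindent{\it Case 3: $n>C_0|\alpha|$.} The Cartesian components of a field $v$ of mode $n$ contain only the angular frequencies $n\pm1$. Therefore
\begin{equation}\label{hardy}
(n-1)\|r^{\sigma-1}v\|\le\|r^\sigma\nabla v\|\,,\qquad\sigma\in\R\,.
\end{equation}
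It follows that $|\langle U^\bot\rot v,v\rangle|\le\frac14\|\nabla v\|^2$, and \eqref{coercive} holds.

Write $w=\nabla^\bot\psi$ with $\psi$ of mode $n$, so that $|\psi|\le r|w|/n$. Let $X=\|r^{-1}\nabla w\|$, and take $\varphi=\nabla^\bot(r^{-2}\psi)\in H^1_{0,\sigma}(\Omega)$. By \eqref{hardy},
\[
\|\varphi\|+\|r^{-2}w\|+\|r\nabla\varphi-r^{-1}\nabla w\|\le CX/n\,.
\]
From $\mathfrak b(\varphi,w)=\langle\varphi,h\rangle$ we thus obtain
\[
X^2\le\frac{C|\alpha|}nX^2+\frac Cn\big(|\lambda|\|w\|+\|h\|\big)X\,.
\]
We fix $C_0$ so large that the first term on the right is at most $X^2/2$. Then $X\le M\|h\|$ by \eqref{adj.1}, and \eqref{adj.2} follows from $\|r^{-\kappa}\nabla w\|\le X^\kappa\|\nabla w\|^{1-\kappa}$.

\medskip
\noindent{\it Case 4: the range \eqref{range}.} Let $K$ and $D$ be as in Lemma \ref{lem.layer}, with $\beta=\alpha n$. In this range $1\le D\le C|\alpha|$. The function
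\[
\omega^b=r^{\frac m2}K(\log r)e^{in\theta}\,,\qquad r>1\,,
\]
solves $\cL\omega^b=0$ in $\Omega$. Up to a factor it is the only solution of mode $n$ in $L^2(\Omega)$. For a function $\omega(r)e^{in\theta}$ we set
\[
N[\omega]=\int_1^\infty r^{1-n}\omega(r)\dd r\,.
\]
Since $|K|\le1$, Lemma \ref{lem.layer} gives
\begin{equation}\label{corrector}
\|r\omega^b\|_{L^2(\Omega)}\le C\,,\qquad|N[\omega^b]|^{-1}\le M\,.
\end{equation}
We shall also use the identity, valid for $v=\nabla^\bot(\psi(r)e^{in\theta})$ and $\omega=\rot v$,
\begin{equation}\label{primitive}
\frac{\rm d}{{\rm d}r}\Big(r^{1-n}\Big(\psi'+\frac nr\psi\Big)\Big)=r^{1-n}\omega(r)\,,\qquad
\Big|\psi'+\frac nr\psi\Big|\le\sqrt2\,|v|\,.
\end{equation}

{\it Uniqueness.} If $(\lambda+A_U)v=0$, then $\rot v$ is a multiple of $\omega^b$. Since $v$ vanishes at $r=1$ and belongs to $L^2$, \eqref{primitive} gives $N[\rot v]=0$. By \eqref{corrector} we get $\rot v=0$, and so $v=0$.

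{\it Existence.} Let $f\in C_0^\infty(\Omega)^2$ be of mode $n$, and let $\omega^1$ and $v^1$ be as in Lemma \ref{lem.whole}. Define
\[
\omega=\omega^1-\frac{N[\omega^1]}{N[\omega^b]}\,\omega^b\quad\text{in }\Omega\,,\qquad
\omega=0\quad\text{in }\R^2\setminus\Omega\,,\qquad v=\cB[\omega]\,.
\]
As $N[\omega]=0$, formula \eqref{BS} shows that $v=0$ for $r\le1$, and that $v\in D(A)$. The field $\lambda v-\Delta v+U^\bot\omega-f$ is irrotational in $\Omega$ and of mode $n\ne0$, so it is a gradient. Thus $(\lambda+A_U)v=Pf$.

In $\R^2$ the difference $v-v^1$ is the Biot-Savart field of a function which equals $-\omega^1$ in the unit disk and a multiple of $\omega^b$ in $\Omega$. Hence \eqref{BS.est} and \eqref{corrector} give
\begin{equation}\label{assemble}
\|v\|\le\|v^1\|+\|\omega^1\|+M|N[\omega^1]|\,,\qquad\|\nabla v\|\le\|\omega^1\|+M|N[\omega^1]|\,.
\end{equation}

It remains to estimate $N[\omega^1]$. Applying \eqref{primitive} to $v^1$, we have for every $r\ge1$
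\[
|N[\omega^1]|\le\int_1^r|\omega^1(t)|\dd t+\sqrt2\,|v^1(r)|\,.
\]
Let $\rho=\max\{1,|\lambda|^{-1/2}\}$, and note that $|\lambda|^{-1/2}\le\rho\le M|\lambda|^{-1/2}$ in the range \eqref{range}. Averaging over $r\in[\rho,2\rho]$ and using the Cauchy-Schwarz inequality, we find
\begin{equation}\label{N.est}
|N[\omega^1]|\le C\rho^{-1}\|v^1\|+C\min\big\{\rho\,\|r^{-1}\omega^1\|,\ (\log2\rho)^{\frac12}\|\omega^1\|\big\}\,.
\end{equation}
The first entry of the minimum and Lemma \ref{lem.whole} (i) give $|N[\omega^1]|\le M|\lambda|^{-1/2}\|f\|$. Since $|\lambda|^{-1/2}\le M|\lambda|^{-1}$, the estimate \eqref{res.1} follows from \eqref{assemble} for $f\in C^\infty_{0,\sigma}(\Omega)$. As $A_U$ is closed, we obtain by density the existence of $R(\lambda)$ and \eqref{res.1} on the whole mode.

If $f=\dv F$, we use the second entry of the minimum and Lemma \ref{lem.whole} (ii). We have $\|F\|\le\|r^\kappa F\|$ and
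\[
1+(\log2\rho)^{\frac12}\le C\rho^{\frac13}\le C\rho^{1-\kappa}\le M|\lambda|^{-\frac{1-\kappa}2}\,.
\]
Thus \eqref{assemble} and \eqref{N.est} give \eqref{res.2}. The proof is complete.
\end{proof}

\begin{corollary}\label{cor.semi}
The operator $-A_U$ generates a bounded analytic semigroup $T(t)$ on $L^2_\sigma(\Omega)$. For $t>0$, $q\in(1,2]$, and $0\le\kappa\le\frac23$,
\begin{align}
\|T(t)f\|+t^{\frac12}\|\nabla T(t)f\|+t^{\frac14}\|T(t)f\|_4&\le C_qM\,t^{-\frac1q+\frac12}\|f\|_q\,,\label{semi.1}\\
\|T(t)P\dv F\|+t^{\frac14}\|T(t)P\dv F\|_4&\le M\,t^{-\frac{1+\kappa}2}\|r^\kappa F\|\,.\label{semi.2}
\end{align}
Here $f\in L^2_\sigma(\Omega)\cap L^q(\Omega)^2$, and $T(t)P\dv$ is extended by density to all $F$ with $r^\kappa F\in L^2(\Omega)^{2\times2}$.
\end{corollary}

\begin{proof}
Let $\lambda_0\ne0$ be purely imaginary and $|\lambda-\lambda_0|\le|\lambda_0|/(2M)$, with $M$ as in \eqref{res.1}. Then $R(\lambda)$ exists, and it is the product, in either order, of $R(\lambda_0)$ and the operator $(1+(\lambda-\lambda_0)R(\lambda_0))^{-1}$, whose norm is at most $2$. Hence \eqref{res.1} and \eqref{res.2} hold, with a new $M$, in a sector $|\arg\lambda|\le\frac\pi2+\frac1M$.

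We write $T(t)$ as the Dunford integral over the two boundary rays of this sector, joined by an arc of radius $1/t$. A bound $M|\lambda|^{-\sigma}$ with $\sigma\in[0,1]$ then becomes a bound $Mt^{\sigma-1}$. This gives the estimates of $\|T(t)f\|$ and $\|\nabla T(t)f\|$ for $q=2$, and the estimate of $\|T(t)P\dv F\|$.

The last one, with $\kappa=0$, is equivalent to $\|\nabla T(t)^*h\|\le Mt^{-1/2}\|h\|$. By the Gagliardo-Nirenberg inequality, $\|T(t)^*h\|_{q'}\le C_qMt^{-1/q+1/2}\|h\|$ with $q'=q/(q-1)$. Duality yields the estimate of $\|T(t)f\|$ in \eqref{semi.1}. The remaining estimates follow from $T(t)=T(t/2)T(t/2)$ and $\|g\|_4^2\le C\|g\|\|\nabla g\|$.
\end{proof}

\section{Stability for the nonlinear problem}\label{sec.nonlinear}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We use Kato's iteration \cite{K}. From now on $M\geq1$ is the fixed constant of Corollary \ref{cor.semi}, and $C$ may depend on $\kappa$ and $q$. Let $\eta=\sup_t\|r^\kappa W(t)\|_4$. We solve the integral equation
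\begin{equation}\label{mild}
v=T(\cdot)v_0-S[v]-B[v,v]\,,
\end{equation}
where
\begin{align*}
S[v](t)&=\int_0^tT(t-s)P\dv\,(W\otimes v+v\otimes W)(s)\dd s\,,\\
B[v,w](t)&=\int_0^tT(t-s)P\dv\,(v\otimes w)(s)\dd s\,.
\end{align*}
For $\mu\in\{0,\frac14,\frac1q-\frac12\}$, all of which are less than $\frac12$, we set
\[
[v]_\mu=\sup_{t>0}t^\mu\big(\|v(t)\|+t^{\frac14}\|v(t)\|_4\big)\,.
\]
Since $\|v\otimes w\|\le s^{-1/2-\mu}[v]_0[w]_\mu$ at time $s$, the estimate \eqref{semi.2} without weight gives
\begin{equation}\label{B.est}
[B[v,w]]_\mu\le CM[v]_0[w]_\mu\,.
\end{equation}

For $S$ we have $\|r^\kappa(W\otimes v+v\otimes W)(s)\|\le2\eta s^{-1/4-\mu}[v]_\mu$. We may apply \eqref{semi.2} with any weight exponent in $[0,\kappa]$, because $r\ge1$. The exponent $\frac12$ gives
\[
\|S[v](t)\|\le2M\eta[v]_\mu\int_0^t(t-s)^{-\frac34}s^{-\frac14-\mu}\dd s\le CM\eta\,t^{-\mu}[v]_\mu\,.
\]
The exponents $0$ and $\kappa$ give
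\[
\|S[v](t)\|_4\le2M\eta[v]_\mu\int_0^tk(t-s)\,s^{-\frac14-\mu}\dd s\,,\qquad
k(\tau)=\tau^{-\frac34}\min\{1,\tau^{-\frac\kappa2}\}\,.
\]
As $\kappa>\frac12$, the kernel $k$ is integrable on $(0,\infty)$ and satisfies $k(\tau)\le\tau^{-1}$. We use the second property for $s<t/2$ and the first for $s>t/2$. The integral is then at most $Ct^{-1/4-\mu}$, so that
\begin{equation}\label{S.est}
[S[v]]_\mu\le CM\eta[v]_\mu\,.
\end{equation}

By \eqref{semi.1} we have $[T(\cdot)v_0]_0\le CM\|v_0\|$. We choose $\gamma$ and $\epsilon$ so that the hypothesis of the theorem makes $M\eta+M^2\|v_0\|$ as small as \eqref{B.est} and \eqref{S.est} require, for all three values of $\mu$. Then the right-hand side of \eqref{mild} is a contraction on the ball $\{[v]_0\le2CM\|v_0\|\}$. Its fixed point $v$ satisfies the first estimate in \eqref{main.1}. Two such solutions satisfy
\begin{equation}\label{lip}
[v-\tilde v]_0\le CM\|v_0-\tilde v_0\|\,.
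\end{equation}
The iterates $v^{(j)}$, starting from $v^{(0)}=0$, also satisfy
\[
[v^{(j+1)}]_\mu\le[T(\cdot)v_0]_\mu+\tfrac12[v^{(j)}]_\mu\,,
\]
and hence $[v]_\mu\le2[T(\cdot)v_0]_\mu$. For $\mu=\frac1q-\frac12$ this and \eqref{semi.1} prove \eqref{main.2}. For $\mu=\frac14$ it shows that solutions with initial data in $C^\infty_{0,\sigma}(\Omega)$ tend to zero. By density and \eqref{lip}, the limit in \eqref{main.1} follows for every admissible $v_0$.

Finally we check that $v$ is the solution in the class \eqref{class}. We have $t^{1/4}\|T(t)v_0\|_4\rightarrow0$ as $t\rightarrow0$, by density. The estimates \eqref{B.est} and \eqref{S.est} involve only the $L^4$ norms on their right-hand sides, and they hold on any interval $(0,t_0)$. It follows that $t^{1/4}\|v(t)\|_4\rightarrow0$, and then that $v(t)\rightarrow v_0$ in $L^2$.

On each interval $(t_0,t_1)$ with $t_0>0$, the tensor $W\otimes v+v\otimes W+v\otimes v$ belongs to $L^2(t_0,t_1;L^2)$. So $v$ is a weak solution of \eqref{NSp} there, with $v\in C([t_0,t_1];L^2_\sigma)\cap L^2(t_0,t_1;H^1_{0,\sigma})$. The energy identity gives
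\[
\frac{\rm d}{{\rm d}t}\|v\|^2+\|\nabla v\|^2\le C(\alpha^2+\eta^4)\|v\|^2\,.
\]
Letting $t_0\rightarrow0$, we see that $v$ belongs to the class \eqref{class}, in which the solution is unique. The proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} Y.~Almog and B.~Helffer, On the stability of laminar flows between plates. Arch. Ration. Mech. Anal. {\bf 241} (2021).

\bibitem{AHL} X.~An, T.~He, and T.~Li, Nonlinear asymptotic stability and transition threshold for 2D Taylor-Couette flows in Sobolev spaces. Comm. Math. Phys. {\bf 405} (2024).

\bibitem{CLWZ} Q.~Chen, T.~Li, D.~Wei, and Z.~Zhang, Transition threshold for the 2-D Couette flow in a finite channel. Arch. Ration. Mech. Anal. {\bf 238} (2020), 125--183.

\bibitem{GHM} I.~Gallagher, M.~Higaki, and Y.~Maekawa, On stationary two-dimensional flows around a fast rotating disk. Math. Nachr. {\bf 292} (2019), 273--308.

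\bibitem{G} J.~Guillod, On the asymptotic stability of steady flows with nonzero flux in two-dimensional exterior domains. Comm. Math. Phys. {\bf 352} (2017), 201--214.

\bibitem{Hi1} M.~Higaki, Note on the stability of planar stationary flows in an exterior domain without symmetry. Adv. Differential Equations {\bf 24} (2019).

\bibitem{Hi2} M.~Higaki, Stability of planar exterior stationary flows with suction. J. Math. Anal. Appl. (2023).

\bibitem{HMN} M.~Higaki, Y.~Maekawa, and Y.~Nakahara, On stationary Navier-Stokes flows around a rotating obstacle in two-dimensions. Arch. Ration. Mech. Anal. {\bf 228} (2018), 603--651.

\bibitem{HW} M.~Hillairet and P.~Wittwer, On the existence of solutions to the planar exterior Navier Stokes system. J. Differential Equations {\bf 255} (2013), 2996--3019.

\bibitem{H} T.~Hishida, Asymptotic structure of steady Stokes flow around a rotating obstacle in two dimensions. In: Mathematical Fluid Dynamics, Present and Future, Springer Proc. Math. Stat. {\bf 183} (2016), 95--137.

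\bibitem{K} T.~Kato, Strong $L^p$-solutions of the Navier-Stokes equation in $\R^m$, with applications to weak solutions. Math. Z. {\bf 187} (1984), 471--480.

\bibitem{LZZ} T.~Li, P.~Zhang, and Y.~Zhang, Nonlinear asymptotic stability of 2-D Taylor-Couette flow in the exterior disk. Preprint (2025).

\bibitem{M} Y.~Maekawa, On stability of steady circular flows in a two-dimensional exterior disk. Arch. Ration. Mech. Anal. {\bf 225} (2017), 287--374.

\bibitem{R} V.~A.~Romanov, Stability of plane-parallel Couette flow. Funct. Anal. Appl. {\bf 7} (1973), 137--146.

\end{thebibliography}

\end{document}
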